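# A minimal conductance at quantum Hall transitions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the longitudinal Landauer conductance of a disordered quantum Hall system stays bounded away from zero at the plateau transition, uniformly in the sample size. For lattice Hamiltonians whose random potential has a Gaussian component, this follows from a Thouless criterion: if the conductance is below a fixed threshold at a single length scale, the energy is exponentially localized. We also obtain the diffusive lower bound 1/2 for the transport exponent, where the known bound is 1/4. For the Chalker–Coddington network at its self-dual point, we prove a uniform conductance bound with an explicit constant, and dynamical delocalization.

## 1. Introduction

### The problem and previous results

Between two Hall plateaus, a disordered sample is expected to conduct no matter how large it is. Simulations give a critical conductance near $0.6\,e^2/h$ [SM]. The best rigorous results I know are the following.

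* Bellissard, van Elst and Schulz-Baldes [BES] and Aizenman and Graf [AG] proved that localization fails somewhere between two plateaus.
* Germinet, Klein and Schenker [GKS] proved that the $p$-th position moment of a random Landau Hamiltonian grows at least like $\tau^{p/4-6}$ in the time $\tau$. This was extended to unbounded potentials in [GKM]. Panati, Rojas-Molina and Rossi [PRR] treated lattice Chern insulators in 2026. The transport exponent obtained in these works is at most $1/4$.
* Finite-volume localization criteria [ASFH] have thresholds that are negative powers of the box size. At a delocalized energy they give lower bounds that tend to zero with the size.
* The critical longitudinal conductivity is known for systems without disorder [MPP].
* For the Chalker–Coddington model [CC], Asch, Bourget and Joye proved localization on cylinders and far from the self-dual point [ABJ1, ABJ2]. They record delocalization at the self-dual point as the expected behaviour.

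To my knowledge, no size-independent lower bound on the conductance at a disordered plateau transition has been proved, nor has delocalization in the Chalker–Coddington model. We prove both.

### Hamiltonians

On $\ell^2(\mathbb Z^2;\mathbb C^N)$ let
$$H=T+W+\lambda V,\qquad \lambda>0 .$$
The three terms are as follows.

* $T$ is bounded and self-adjoint, has range $R\ge1$ in the maximum norm $|\cdot|$, and commutes with the magnetic translations of a constant field, possibly zero.
* $W=\bigoplus_x W_x$, where the $W_x$ are i.i.d. Hermitian matrices with an arbitrary law.
* $V=\bigoplus_x v_x\mathbf 1$, where the $v_x$ are i.i.d. standard Gaussians independent of $W$.

Write $G(z)=(H-z)^{-1}$ and $\eta=\operatorname{Im}z$, and let $\|\cdot\|_2$ be the Hilbert–Schmidt norm. Call $E\in\mathbb R$ *localized* if, for some $C_0,\mu>0$,
$$\mathbb E\|G(x,y;E+i\eta)\|^{1/2}\le C_0e^{-\mu|x-y|}\qquad(0<\eta\le1).\tag{1.1}$$
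At such an energy the Fermi projection $P_E=1_{(-\infty,E]}(H)$ has a Chern number
$$\operatorname{Ch}(E)=2\pi i\,\mathbb E\operatorname{Tr}\big(P_E[[X_1,P_E],[X_2,P_E]]\big)(0,0).$$

We measure conductance in the Corbino geometry, where no edge joins the two contacts. Fix an integer $L\ge8R$, put $\gamma=1/L$, and tile $\mathbb Z^2$ by $L\times L$ *blocks*. For a block $A$, let $\Lambda$ be the square of $5\times5$ blocks centred at $A$, and let $Y_1$ be its outer ring of 16 blocks. Attach wide-band leads of coupling $\gamma$ to the sites of $A$ and $Y_1$. The ring of width $L$ between them carries no leads.

Let $H_\Lambda$ be the restriction of $H$ to $\Lambda$. The scattering matrix on $\ell^2(A\cup Y_1)$ is
$$S_L(z)=1+2i\gamma\,\chi_{A\cup Y_1}G^L(z)\chi_{A\cup Y_1},\qquad G^L(z)=(H_\Lambda-z-i\gamma\chi_{A\cup Y_1})^{-1}.$$
It is rational in $z$ and contractive for $\eta>0$, so it extends continuously to real $z$. The Landauer conductance, in units of $e^2/h$, is
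$$g_L(z)=\|\chi_AS_L(z)\chi_{Y_1}\|_2^2 .$$

**Theorem 1 (Thouless criterion).** There are $\varepsilon_*,C>0$, depending only on $\|T\|,R,N,\lambda$, such that the following holds for every $E\in\mathbb R$.

(a) If $\mathbb E\min\{1,g_L(E)\}<\varepsilon_*$ for one $L\ge 8R$, then $E$ is localized. Moreover, for all $z$ near $E$ with $\eta>0$,
$$\mathbb E\|G(x,y;z)\|^{1/2}\le CL^{1/2}\,2^{-|x-y|/(3L)}.$$

(b) If $E$ is localized, then $\mathbb E\,g_L(E)^{1/4}\to0$ exponentially fast in $L$.

**Theorem 2 (plateau transition).** Let $E_-<E_+$ be localized energies with $\operatorname{Ch}(E_-)\ne\operatorname{Ch}(E_+)$. Then there is $E_c\in(E_-,E_+)$ such that
$$\mathbb P\big(g_L(E_c)\ge\varepsilon_*/2\big)\ge\varepsilon_*/2\qquad\text{for every }L\ge8R.\tag{1.2}$$
If $\mathcal X\in C_c^\infty(\mathbb R)$ equals 1 near $E_c$ and $p\ge0$, then there is $c>0$ such that for all large $\tau$,
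$$\frac2\tau\int_0^\infty e^{-2t/\tau}\sum_x|x|^p\,\mathbb E\big\|\big(e^{-itH}\mathcal X(H)\big)(x,0)\big\|_2^2\,dt\ \ge\ c\,\tau^{(p-3)/2}.\tag{1.3}$$

Section 4 verifies the hypothesis for the Hofstadter model with weak Gaussian disorder.

### The Chalker–Coddington model

The nodes are the points of $\mathbb Z^2$, called even or odd according to $x_1+x_2$. The links are the nearest-neighbour edges. Horizontal links point to their even endpoint and vertical links to their odd endpoint.

Each node $x$ carries a $2\times2$ unitary $s_x$ from its incoming to its outgoing links. Together these define a unitary $U$ on $\ell^2(\text{links})$. The $s_x$ are independent, and their law is invariant under left and right multiplication by diagonal unitaries. At the *self-dual point* all entries of $s_x$ have modulus $2^{-1/2}$.

Take a rectangle of $4L$ columns and $L$ rows of nodes, with all boundary links open. Let $\Gamma_L$ be its mean total transmission from bottom to top. With Euclidean distances between midpoints of links, put
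$$M_p(n)=\mathbb E\sum_{e'}\operatorname{dist}(e',e)^p|U^n(e',e)|^2 .$$

**Theorem 3.** At the self-dual point:

(a) $\Gamma_L\ge10^{-5}$ for every $L\ge1$. The same bound holds for the mean conductance of a square annulus of width $L$ whose hole has side at least $4L$.

(b) For every $p>2$,
$$\limsup_{n\to\infty}\frac{M_p(n)}{n^{p/2}}>0,\qquad\text{and also}\qquad\limsup_{n\to\infty}\frac{(\log n)^5M_2(n)}{n}>0 .$$

These theorems do not identify the critical value of the conductance, and they do not assert a positive Kubo conductivity or continuous spectrum. The proofs of Theorems 1 and 2 need the Gaussian component, so they do not cover the bounded potentials of [GKS, PRR].

### Method and credit

The starting point is the idea of Schulz-Baldes and Stoiber [SS] that an index is controlled by a Schatten norm of the Hankel operator $Pa(1-P)$ of a symbol $a$, with no smoothness required. They use this to turn nonzero invariants into delocalization.

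The Landauer conductance is exactly the squared Hilbert–Schmidt norm of the Hankel operator of the scattering matrix. We work in this norm at one length scale and avoid pointwise bounds, which would cost powers of $L$. Section 5 is a one-scale version of the one-dimensional index theorem of [SS]. Section 6 decomposes a Hankel matrix dyadically, as in their Peller criterion.

We also use Lloyd's Cauchy averaging, Kolmogorov's inequality for functions with positive real part, and the fractional moment scheme of [AM, ASFH]. Lemma 4 is a form of the dimension-free estimate in [AENSS]. That block averages fluctuate on the scale $L^{-d/2}$ is the observation behind [CCFS].

Cauchy averaging over contacts and dimension-free bounds also appear in the recent preprint [OAI] on pure point spectrum for the non-magnetic planar Anderson model. There, the vanishing of an infinite-volume scattering energy is upgraded to a fractional moment bound.

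Theorem 1 rests on a coincidence in two dimensions. The mean of the potential over a block fluctuates by about $1/L$. A cutoff function at scale $L$ has a commutator with $H$ of the same size.

## 2. Two averaging lemmas

In Sections 2 and 3, $\eta>0$ unless a limit is taken. The constants $C,c>0$ depend only on $\|T\|,R,N,\lambda$.

Call $K=K_0-i\Theta$ *dissipative* if $K_0$ is self-adjoint and $\Theta\ge0$ is bounded. Its resolvent $\mathcal G=(K-z)^{-1}$ satisfies
$$\operatorname{Im}\mathcal G=\mathcal G^*(\eta+\Theta)\mathcal G=\mathcal G(\eta+\Theta)\mathcal G^* .\tag{2.1}$$
If $\Theta\ge\gamma\chi_Y$ and $q=\chi_Yq$, this gives $\gamma\|\chi_Y\mathcal Gq\|^2\le\|q\|\,\|\chi_Y\mathcal Gq\|$. Hence
$$\|\chi_Y\mathcal G\chi_Y\|\le1/\gamma .\tag{2.2}$$
Let $\nu(dt)=\gamma\,dt/(\pi(t^2+\gamma^2))$. The function $t\mapsto(K+t\chi_Y-z)^{-1}$ is bounded and holomorphic for $\operatorname{Im}t<\eta/2$. Poisson's formula therefore gives
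$$\int(K+t\chi_Y-z)^{-1}\nu(dt)=(K-i\gamma\chi_Y-z)^{-1}.\tag{2.3}$$

**Lemma 4.** Let $K$ be dissipative, $Y$ finite, and $F(t)=\chi_Y(K+t\chi_Y-z)^{-1}\chi_Y$. For every matrix $Q$ defined on $\ell^2(Y)$ and every $q\in\ell^2(Y)$,
$$\int\|QF(t)q\|^{1/2}\nu(dt)\le C\big(\gamma^{-1}\|Q\|_2\|q\|\big)^{1/2}.$$

*Proof.* For $q\neq0$, the function $h(t)=-i\langle q,F(t)q\rangle$ has positive real part in the closed lower half-plane. So $|h|^{1/2}\le\sqrt2\operatorname{Re}h^{1/2}$. Poisson's formula and (2.2) give
$$\int|h|^{1/2}d\nu\le\sqrt2\,|h(-i\gamma)|^{1/2}\le\sqrt{2/\gamma}\,\|q\| .$$
By polarization and homogeneity,
$$\int|\langle q',F(t)q\rangle|^{1/2}d\nu\le C(\gamma^{-1}\|q'\|\|q\|)^{1/2}.$$
Take $q'=Q^*\xi$, where $\xi$ is a standard complex Gaussian vector, and average over $\xi$. The claim follows from $\mathbb E\|Q^*\xi\|^{1/2}\le\|Q\|_2^{1/2}$ and from $\mathbb E|\langle\xi,u\rangle|^{1/2}=c\|u\|^{1/2}$, where $c$ is absolute. ∎

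For a block $b$, let $m_b=\lambda L^{-2}\sum_{x\in b}v_x$. These means are independent centred Gaussians of variance $\lambda^2\gamma^2$. They are independent of $W$ and of the fluctuations $\lambda v_x-m_b$, $x\in b$. The law of each $m_b$ is at most $C\nu$, uniformly in $L$.

For a finite union of blocks $Z$, replace each mean in $Z$ by $-i\gamma$:
$$H_Z=H-\sum_{b\subset Z}(m_b+i\gamma)\chi_b,\qquad G_Z=(H_Z-z)^{-1}.$$
This operator acts on the whole lattice; only $H_\Lambda$ denotes a restriction. Fix a unit vector $\delta$ supported at a site $y$, and set
$$u_Z=\|\chi_ZG_Z\delta\|,\qquad\Phi(b)=\mathbb E\,u_b^{1/2}.$$
Let $\mathbb E_Z$ denote the average over the means $m_b$, $b\subset Z$. Note that $u_Z$ does not depend on these means.

**Lemma 5.** If $Z$ consists of at most 41 blocks, then
$$c\,u_Z^{1/2}\le\max_{b\subset Z}\mathbb E_Z\,u_b^{1/2}\le C\,u_Z^{1/2}.$$

*Proof.* Write $\int$ for the integral in which the means in $Z$ are independent with law $\nu$. On nonnegative functions, $\mathbb E_Z\le C\int$.

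By (2.3), $\int G_b=G_Z$ for each $b\subset Z$. By (2.1),
$$\gamma\int u_b^2+\eta\int\|G_b\delta\|^2=\operatorname{Im}\langle\delta,G_Z\delta\rangle=\gamma u_Z^2+\eta\|G_Z\delta\|^2 .$$
Convexity gives $\int\|G_b\delta\|^2\ge\|G_Z\delta\|^2$. Therefore
$$\int u_b^2\le u_Z^2,\tag{2.4}$$
which proves the upper bound.

For the lower bound, assume $u_Z>0$ and choose $b$ with $\|\chi_bG_Z\delta\|^2\ge u_Z^2/41$. In each mean, $\log u_b$ is subharmonic and bounded above on the lower half-plane. Hence
$$\int\log u_b\ge\log\|\chi_bG_Z\delta\|\ge\log u_Z-\tfrac12\log41 .$$
By (2.4), $\int\log_+(u_b/u_Z)\le\frac12$. Together these give $\int\log_+(u_Z/u_b)\le3$, so $\mathbb E_Z\log_+(u_Z/u_b)\le C$. Jensen's inequality now yields $\mathbb E_Zu_b^{1/2}\ge e^{-C/2}u_Z^{1/2}$. ∎

Apply the upper bound to the union of $b$ and the block containing $y$, and use (2.2). This gives
$$\sup_b\Phi(b)\le CL^{1/2}.\tag{2.5}$$

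## 3. Proof of Theorem 1

Given a block $A$, let $Y_2$ be the ring of 24 blocks surrounding $\Lambda$. Put $Y=Y_1\cup Y_2$ and $Z=A\cup Y$, so that $Z$ has 41 blocks.

Choose functions $f_1,f_2$ with values in $[0,1]$ and Lipschitz constants at most $C/L$, such that:

* $f_1=1$ within distance $R$ of $\Lambda\setminus Y_1$, and $f_1=0$ within distance $R$ of $\Lambda^c$;
* $f_2=0$ within distance $R$ of $\Lambda$, and $f_2=1$ within distance $R$ of $(\Lambda\cup Y_2)^c$.

Then
$$[T,f_j]=\chi_{Y_j}[T,f_j]\chi_{Y_j},\qquad\|[T,f_j]\|\le C\gamma .\tag{3.1}$$
Set $\kappa_L(z)=\mathbb E\min\{1,g_L(z)\}$. By covariance it does not depend on $A$. By bounded convergence it is continuous on the closed upper half-plane.

**Proposition 6.** If $y\notin\Lambda\cup Y_2$, then
$$\Phi(A)\le C_1\,\kappa_L(z)^{1/4}\max_{b\subset Z}\Phi(b),$$
where $C_1$ depends only on $\|T\|,R,N,\lambda$.

*Proof.* Let $G^{\rm in}$ and $G^{\rm out}$ be the resolvents at $z$ of the restrictions of $H_Z$ to $\Lambda$ and $\Lambda^c$. Put
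$$a=2\gamma\|\chi_AG^{\rm in}\chi_{Y_1}\|_2,\qquad w=\|\chi_{Y_2}G^{\rm out}\delta\| .$$
The variables $a$ and $w$ are independent, and neither depends on the means in $Z$.

*Step 1: $w$ is comparable to $u_Z$.* The geometric resolvent identities are
$$G_Zf_2=f_2G^{\rm out}-G_Z[T,f_2]G^{\rm out},\qquad G^{\rm out}f_2=f_2G_Z-G^{\rm out}[T,f_2]G_Z .$$
Apply them to $\delta=f_2\delta$, and use (2.2) and (3.1). This gives
$$cw\le u_Z\le Cw.\tag{3.2}$$
By Lemma 5 it follows that
$$\mathbb E_Zu_A^{1/2}\le Cw^{1/2}.\tag{3.3}$$

*Step 2: factorization.* We have $H_A=H_Z+D$, where $D=\sum_{b\subset Y}(m_b+i\gamma)\chi_b$. Define
$$B_1=[f_1,T]+f_1D,\qquad B_2=[T,f_2]+Df_2 .$$
Then $B_j=\chi_{Y_j}B_j\chi_{Y_j}$, and
$$f_1G_A=G^{\rm in}f_1-G^{\rm in}B_1G_A,\qquad G_Af_2=f_2G^{\rm out}-G_AB_2G^{\rm out}.$$
The second identity gives $\chi_AG_A\delta=-\chi_AG_AB_2G^{\rm out}\delta$. The first gives $\chi_AG_A\chi_{Y_2}=-\chi_AG^{\rm in}B_1G_A\chi_{Y_2}$. Hence
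$$\chi_AG_A\delta=(\chi_AG^{\rm in}B_1)(\chi_YG_A\chi_Y)(B_2G^{\rm out}\delta).\tag{3.4}$$

Let $t$ be the average of the 40 means in $Y$, and put $m_b'=m_b-t$. Then $t$ is independent of $(m'_b)$. Its law, multiplied by $1+|t|/\gamma$, is at most $C\nu$. Put $\rho=1+\max_b|m'_b|/\gamma$, so that $\mathbb E\rho\le C$.

As a function of $t$, the middle factor of (3.4) has the form $F(t)$ of Lemma 4. Each $B_j$ is affine in $t$. Expanding both gives
$$u_A\le(1+|t|/\gamma)^2\sum_{k,l=0}^1\|Q_kF(t)q_l\| ,$$
where $Q_k$ and $q_l$ do not depend on $t$, and
$$\|Q_k\|_2\le C\rho a,\qquad\|q_l\|\le C\rho\gamma w .$$
Lemma 4 yields $\mathbb E_Zu_A^{1/2}\le C(aw)^{1/2}$. All powers of $\gamma$ have cancelled.

Together with (3.3), this gives $\mathbb E_Zu_A^{1/2}\le C\min\{1,a\}^{1/2}w^{1/2}$. Take expectations, and use independence, (3.2) and the lower bound of Lemma 5:
$$\Phi(A)\le C\,\mathbb E\big[\min\{1,a\}^{1/2}\big]\sum_{b\subset Z}\Phi(b).\tag{3.5}$$

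*Step 3: comparison of $a$ with the conductance.* The operators defining $G^{\rm in}$ and $G^L$ differ only by the 17 means in $A\cup Y_1$. Let $\mathcal E$ be the event that all these means lie in $[-\gamma,\gamma]$. It is independent of $a$, and $\mathbb P(\mathcal E)\ge c$.

On $\mathcal E$, remove the means first on $A$ and then on $Y_1$. By the resolvent identity and (2.2), the first operation multiplies $\chi_AG^L\chi_{Y_1}$ on the left by an operator of norm at most 2. The second multiplies the result on the right by such an operator. So $a\le4\sqrt{g_L(z)}$ on $\mathcal E$. Consequently
$$c\,\mathbb E\big[\min\{1,a\}^{1/2}\big]\le2\,\mathbb E\big[\min\{1,g_L\}^{1/4}\big]\le2\kappa_L(z)^{1/4}.$$
Insert this in (3.5). ∎

**Proof of (a).** Put $\varepsilon_*=(2C_1)^{-4}$. If $\kappa_L(E)<\varepsilon_*$, then $\kappa_L(z)<\varepsilon_*$ for $z$ near $E$.

For such $z$, let $A$ be at least four blocks from the block of $y$. Proposition 6 bounds $\Phi(A)$ by half the maximum of $\Phi$ within three blocks of $A$. Iterating, and ending with (2.5), we get
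$$\Phi(b)\le CL^{1/2}2^{-|x-y|/(3L)}\qquad(x\in b).$$
To pass to $G=G(z)$, use
$$G\delta=G_b\delta-(m_b+i\gamma)G\chi_bG_b\delta .$$
Let $\delta'$ be a unit vector at $x\in b$. Lemma 4, with $t=m_b$ and $Q=\langle\delta',\cdot\,\rangle$, gives
$$\mathbb E_b|\langle\delta',G\delta\rangle|^{1/2}\le Cu_b^{1/2}.$$
Summing over bases of the two fibres proves the stated bound. For $\eta$ bounded away from zero, (1.1) is the Combes–Thomas estimate. So $E$ is localized. ∎

**Proof of (b).** Let $G'=(H-z-i\gamma\chi_{A\cup Y_1})^{-1}$. The identity $f_1G^L=G'f_1+G'[T,f_1]G^L$, with (2.2) and (3.1), gives
$$\|\chi_AG^L\chi_{Y_1}\|_2\le C\|\chi_AG'\chi_{Y_1}\|_2 .$$
Let $F$ and $F'$ be the compressions of $G$ and $G'$ to $A\cup Y_1$. The resolvent identity says $1+i\gamma F'=(1-i\gamma F)^{-1}$. Hence
$$[\chi_A,F']=(1+i\gamma F')[\chi_A,F](1+i\gamma F').$$
Since $\|1+i\gamma F'\|\le2$, we obtain
$$g_L(z)\le C\gamma^2\sum_{x\in A,\ x'\in Y_1}\big(\|G(x,x';z)\|_2^2+\|G(x',x;z)\|_2^2\big).\tag{3.6}$$
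Here $|x-x'|>L$. Take fourth roots term by term, use (1.1), and let $\eta\downarrow0$ by Fatou's lemma. This gives $\mathbb E\,g_L(E)^{1/4}\le CC_0L^4e^{-\mu L}$. ∎

## 4. Proof of Theorem 2

We use two standard facts.

**(F1)** [AG] If (1.1) holds, then $E$ is almost surely not an eigenvalue, and $\mathbb E\|P_E(x,y)\|\le C'e^{-\mu'|x-y|}$. The constants depend only on $C_0,\mu,T$.

This follows by integrating $G(x,y)$, $x\neq y$, along $E+i\mathbb R$. For $|\eta|\le1$ one uses $\|G(x,y)\|\le|\eta|^{-1/2}\|G(x,y)\|^{1/2}$. For $|\eta|\ge1$ one uses the Combes–Thomas bound $C\eta^{-2}e^{-c|x-y|}$. The potential need not be bounded.

**(F2)** [BES, AG] For an ergodic covariant projection with this decay, the Chern number is almost surely a Fredholm index, and hence an integer. The Sobolev index theorem of [SS] generalizes this formula.

### The conductance

Suppose every energy in $[E_-,E_+]$ is localized. By both parts of Theorem 1, compactness and the Combes–Thomas estimate, (1.1) holds with uniform constants on this interval.

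Up to a constant factor, $\operatorname{Ch}(E)$ equals
$$\sum_{x,y}(x_1y_2-x_2y_1)\,\mathbb E\operatorname{Tr}P_E(0,x)P_E(x,y)P_E(y,0).\tag{4.1}$$
By (F1), each term is continuous in $E$ and the series converges uniformly. By (F2), $\operatorname{Ch}$ is therefore constant, a contradiction.

So some $E_c\in(E_-,E_+)$ is not localized. Theorem 1(a) gives $\kappa_L(E_c)\ge\varepsilon_*$ for every $L\ge8R$, which implies (1.2).

### The transport bound

Changing the energy by $s$ amounts to shifting the $25L^2$ Gaussians in $\Lambda$ by $s/\lambda$. The total variation distance between the two laws is at most $5L|s|/\lambda$. With $r=\lambda\varepsilon_*/(20L)$, this gives
$$\kappa_L(E')\ge\varepsilon_*/2\qquad(|E'-E_c|\le2r).\tag{4.2}$$

Let $z=E+i\eta$ with $|E-E_c|\le r$ and $0<\eta\le r$. Let $\omega_z$ be the harmonic measure of $z$ on $\mathbb R$. It gives mass at least $1/2$ to the interval in (4.2), and $S_L(z)=\int S_L(E')\,\omega_z(dE')$. Using (2.1),
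$$\int\|S_L(E')-S_L(z)\|_2^2\,\omega_z(dE')\le\operatorname{Tr}\big(1-S_L(z)^*S_L(z)\big)=4\gamma\eta\|G^L\chi_{A\cup Y_1}\|_2^2\le4\eta\operatorname{Im}\operatorname{Tr}G^L(z).$$

Next, $G^L(x,x)=(\lambda v_x+B)^{-1}$, where $B$ does not depend on $v_x$ and $\operatorname{Im}B<0$. Since $\int\operatorname{Im}\operatorname{Tr}(t+B)^{-1}dt=\pi N$, we have the Wegner bound $\mathbb E\operatorname{Im}\operatorname{Tr}G^L\le CL^2$.

Average the inequality
$$\min\{1,g_L(E')\}\le2g_L(z)+2\|S_L(E')-S_L(z)\|_2^2$$
over $\omega_z$ and the disorder. The result is
$$\varepsilon_*/4\le2\,\mathbb E g_L(z)+C\eta L^2 .$$
Take $\eta=1/\tau$ and $L=\lfloor\theta\sqrt\tau\rfloor$, with $\theta>0$ small and fixed. For large $\tau$ we have $\eta\le r$ and $\mathbb Eg_L(z)\ge\varepsilon_*/16$. By (3.6) and covariance,
$$\sum_{|x|>L}\mathbb E\|G(x,0;E+i/\tau)\|_2^2\ge c\qquad(|E-E_c|\le r).\tag{4.3}$$

It remains to insert $\mathcal X$. For large $\tau$, the functions $\varphi_z(s)=(1-\mathcal X(s))/(s-z)$ are uniformly bounded in the Sobolev space $H^2(\mathbb R)$. Duhamel's formula gives
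$$\|[X_j,\varphi_z(H)]\|\le C\int|t\,\hat\varphi_z(t)|\,dt=O(1).$$
Hence $\sum_{|x|>L}\|\varphi_z(H)(x,0)\|_2^2=O(L^{-2})$. So (4.3) also holds for $G\mathcal X(H)=G-\varphi_z(H)$, with a smaller constant.

By Plancherel's theorem, the left side of (1.3) is
$$\frac1{\pi\tau}\int\sum_x|x|^p\,\mathbb E\big\|\big(G(E+i/\tau)\mathcal X(H)\big)(x,0)\big\|_2^2\,dE\ \ge\ c\,\tau^{-1}rL^p\ \ge\ c'\tau^{(p-3)/2}.\qquad∎$$

### An example

Let $N=1$ and $W=0$. Let $E_\pm\notin\sigma(T)$ be energies at which $T$ has different Chern numbers, as in the Hofstadter model. We check the hypothesis of Theorem 2 for small $\lambda$ by Aizenman's weak-disorder argument [A].

As a function of $v_x$, the entry $G(x,y)$ has the form $\beta/(v_x-\alpha)$. The ratio
$$\mathbb E\big[|v|^{1/2}|v-\alpha|^{-1/2}\big]\big/\,\mathbb E|v-\alpha|^{-1/2}$$
is bounded on $\mathbb C$, since it is continuous and has a finite limit at infinity.

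Let $\phi(x)=\mathbb E|G(x,0;E_\pm+i\eta)|^{1/2}$, a bounded function. The resolvent identity gives
$$\phi\le k+C\lambda^{1/2}\,k*\phi ,$$
where $k$ decays exponentially and does not depend on $\eta\in(0,1]$ or $\lambda$. Iteration proves (1.1), uniformly for $0\le\lambda\le\lambda_0$. By (F1) and strong resolvent convergence, (4.1) is continuous in $\lambda$. By (F2), the Chern numbers at $E_\pm$ equal those of $T$.

## 5. Proof of Theorem 3(a)

The law of the self-dual network is invariant under even translations, quarter-turns about plaquette centres, and reflections in columns of nodes. So $M_p$ does not depend on the starting link. Likewise $\Gamma=\Gamma_L$ does not depend on the position or orientation of the rectangle, or on which long side is the source. Here we use that $4L$ is even, so a reflection exchanges the two parities of a corner.

For a finite node set $\Lambda$, let $\operatorname{In}\Lambda$ and $\operatorname{Out}\Lambda$ be the links entering and leaving it. Let $K_\Lambda$ be $U$ times the projection onto the links whose head lies in $\Lambda$. The scattering matrix is
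$$S_\Lambda=\sum_{n\ge1}P_{\operatorname{Out}\Lambda}K_\Lambda^nP_{\operatorname{In}\Lambda}.\tag{5.1}$$
The series converges because the eigenvectors of $K_\Lambda$ with unimodular eigenvalues decouple from the boundary. Current conservation makes $S_\Lambda$ unitary.

**Lemma 7.** Let $\Lambda'\subset\Lambda$, let $O=\operatorname{Out}\Lambda'\cap\operatorname{Out}\Lambda$, and let $e\in\operatorname{In}\Lambda'\cap\operatorname{In}\Lambda$.

(i) $\mathbb E|S_\Lambda(e',e)|^2\ge\mathbb E|S_{\Lambda'}(e',e)|^2$ for $e'\in O$.

(ii) $\mathbb E\|S_\Lambda e-P_OS_{\Lambda'}e\|^2=\mathbb E\|(1-P_O)S_{\Lambda'}e\|^2$.

The same holds for the adjoints, with inputs and outputs exchanged. In addition, $\mathbb E|K_\Lambda^n(e',e)|^2\le\mathbb E|U^n(e',e)|^2$ for all links $e,e'$.

*Proof.* Multiplying all $s_x$ by a common phase preserves the law. So the terms of (5.1) are orthogonal in $L^2(\mathbb P)$, entry by entry. The series converges in $L^2$, because $\sum_n\|P_{\operatorname{Out}\Lambda}K_\Lambda^ne\|^2\le1$.

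Now multiply only the $s_x$ with $x\notin\Lambda'$ by a phase $\zeta$. Then $K_\Lambda^n$ becomes a polynomial in $\zeta$ with constant term $K_{\Lambda'}^n$. So $P_OS_{\Lambda'}e$ and $S_\Lambda e-P_OS_{\Lambda'}e$ are orthogonal in $L^2$, entry by entry. This gives (i), and with unitarity it gives (ii). The other assertions follow in the same way. ∎

By (i), the claim about annuli follows from the bound on $\Gamma$.

The plan is to show that small $\Gamma$ would force the flow of the scattering matrix along the boundary, in the sense of Kitaev [K], to be close to a deterministic integer. Reflection symmetry centres this flow at a half-integer. A similar use of a statistical symmetry appears in the physics literature [FHEA].

Take $\Lambda=[-100L,100L]\times[1,2L]$ and $S=S_\Lambda$. Label the bottom links by their columns. Even columns are inputs and odd columns are outputs.

**Step 1: long jumps are rare.** Let $I\subset[-40L,40L)$ consist of $2L$ consecutive columns, and let $P_I$ project onto the inputs in $I$. Let $B$ be the $4L\times L$ rectangle in rows $1,\dots,L$ centred on $I$. Let $S^I$ be the part of $S_BP_I$ that exits through the bottom.

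By Lemma 7(ii), $\mathbb E\|SP_I-S^I\|_2^2$ is the mean transmission in $B$ from $I$ to the other three sides. The top contributes at most $\Gamma$.

For the right side, let $B'$ be the rightmost $L\times L$ square of $B$. Its inputs do not meet $I$. The adjoint form of (ii), for $B'\subset B$, bounds the contribution by the mean left-to-right transmission of $B'$. This is at most $\Gamma$ by (i). The left side is the same. Therefore
$$\mathbb E\|SP_I-S^I\|_2^2\le3\Gamma.\tag{5.2}$$
The same argument applies to $S^*$.

Call an entry $S(b,a)$ *short* if $a$ and $b$ are bottom links with $|a-b|<4L$. The matrix $S^I$ has only short entries. Let $\Delta$ be the sum of $|S(b,a)|^2$ over the non-short entries for which $a$ or $b$ is a bottom link in $[-40L,40L)$. Using 40 intervals for $S$ and 40 for $S^*$, we get
$$\mathbb E\Delta\le240\,\Gamma.\tag{5.3}$$

**Step 2: the flow.** For $c\in\mathbb Z+\frac12$, put
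$$\varphi(c)=\sum_{\text{short}}|S(b,a)|^2\,(1_{a<c}-1_{b<c}).$$
The rows and columns of $S$ have norm one. So for $c<c'$ in the window, $\varphi(c')-\varphi(c)$ is within $\Delta$ of the number of inputs minus the number of outputs in $(c,c')$. With $c_j=4Lj-\frac12$, this gives
$$|\varphi(c_3)-\varphi(c_0)|\le\Delta,\qquad|\varphi(\tfrac12)-\varphi(-\tfrac12)-1|\le\Delta.\tag{5.4}$$
Reflection in column 0 shows that
$$\varphi(\tfrac12)\ \text{ and }\ -\varphi(-\tfrac12)\ \text{ have the same law.}\tag{5.5}$$

**Step 3: the flow is close to an integer.** Let $I_k=[4Lk,4L(k+1))$ and fix $j\in\{0,3\}$. Let $P$ project onto the inputs in $I_{j-1}\cup I_j$, and $Q$ onto the outputs in $I_j\cup\dots\cup I_{j+3}$. Put $X_j=QSP$ and $M=X_j^*X_j$.

The interval $I_j$ contains $2L$ inputs. Counting short entries gives
$$|\operatorname{Tr}M-2L-\varphi(c_j)|\le2\Delta .$$
Since $S^*QS$ is a projection,
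$$\operatorname{Tr}(M-M^2)=\|(1-P)S^*QSP\|_2^2 .$$
To bound this Hankel operator, write $1-P=P'+P''$, where $P'$ projects onto the inputs in $I_{j+1}\cup I_{j+2}$. Let $Q'$ project onto the outputs in $I_j\cup I_{j+1}$. Each of
$$(1-Q)SP',\qquad(Q-Q')SP,\qquad Q'SP''$$
contains only entries counted in $\Delta$, so each has Hilbert–Schmidt norm at most $\sqrt\Delta$. Moreover,
$$P'S^*QSP=-P'S^*(1-Q)SP,\qquad P''S^*QSP=P''S^*Q'SP+P''S^*(Q-Q')SP.$$
Hence $\operatorname{Tr}(M-M^2)\le5\Delta$.

Let $n_j$ be the number of singular values of $X_j$ above $2^{-1/2}$, minus $2L$. Since $\min\{\mu,1-\mu\}\le2\mu(1-\mu)$ on $[0,1]$,
$$|\varphi(c_j)-n_j|\le12\Delta.\tag{5.6}$$

**Step 4: independence.** Split $I_{j-1}\cup I_j$ into four intervals $I$ of length $2L$, and put $\tilde X_j=Q\sum_IS^I$. By (5.2),
$$\mathbb E\|X_j-\tilde X_j\|_2^2\le12\Gamma.$$
Define $\tilde n_j$ from $\tilde X_j$ as $n_j$ was defined from $X_j$. Then $\tilde n_0$ depends only on the nodes in columns $[-5L,5L)$, and $\tilde n_3$ only on those in $[7L,17L)$. These two integers are independent and identically distributed.

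Let $\mathcal E$ be the event that $\Delta\le1/100$ and $\|X_j-\tilde X_j\|\le1/5$ for $j=0,3$. By Markov's inequality,
$$\mathbb P(\mathcal E^c)\le q:=24600\,\Gamma .$$
On $\mathcal E$, every eigenvalue $\mu$ of $M$ satisfies $\mu(1-\mu)\le1/20$. So every singular value of $X_j$ is more than $1/5$ away from $2^{-1/2}$, and $\tilde n_j=n_j$. By (5.4) and (5.6), $|\tilde n_0-\tilde n_3|\le1/4$, so $\tilde n_0=\tilde n_3$.

It follows that $\sum_k\mathbb P(\tilde n_0=k)^2\ge1-q$. Hence $\mathbb P(\tilde n_0=k)\ge1-q$ for some deterministic integer $k$. With probability at least $1-2q$, we therefore have both
$$|\varphi(-\tfrac12)-k|<\tfrac14\qquad\text{and}\qquad|\varphi(\tfrac12)-(k+1)|<\tfrac14 .$$
By (5.5), the event $|\varphi(\frac12)+k|<\frac14$ also has probability at least $1-2q$. Since $|2k+1|\ge1$, these two events for $\varphi(\frac12)$ are disjoint. Thus $q\ge1/4$, and $\Gamma\ge1/98400>10^{-5}$. ∎

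## 6. Proof of Theorem 3(b)

Let $\Lambda=[1,4L]\times[1,L]$. Let $K=K_\Lambda$ act on the links touching $\Lambda$, of which there are at most $16L^2$. The *height* of a link is the second coordinate of its midpoint. Let $P_-$ project onto the bottom inputs, at height $\frac12$, and $P_+$ onto the top outputs, at height $L+\frac12$.

Since $K^*K\le1-P_+$ and $KK^*\le1-P_-$, telescoping gives
$$\sum_{k\ge0}K^{*k}P_+K^k\le1,\qquad\sum_{k\ge0}K^kP_-K^{*k}\le1.\tag{6.1}$$
Put $t_i=\mathbb E\|P_+K^iP_-\|_2^2$. By the orthogonality in the proof of Lemma 7, $\Gamma_L=\sum_{i\ge1}t_i$. Define
$$\alpha_n(h)^2=\sum_{0\le k<n}\mathbb E\|P_+K^k1_{\le h}\|_2^2,\qquad\beta_n(h)^2=\sum_{0\le k<n}\mathbb E\|1_{>h}K^kP_-\|_2^2 ,$$
where the indicators refer to height. By (6.1), both sums are at most $16L^2$.

**Dyadic decomposition.** Consider the Hankel matrix $(P_+K^{k+k'}P_-)_{0\le k,k'<n}$. Insert $1=1_{\le h}+1_{>h}$ between $K^k$ and $K^{k'}$, and use (6.1). This gives
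$$\frac n2\sum_{n/2\le i<n}t_i\le\sum_{k,k'<n}t_{k+k'}\le(\alpha_n(h)+\beta_n(h))^2\le64L^2 .$$
So the dyadic values $n>10^8L^2$ contribute at most $256\cdot10^{-8}$ to $\Gamma_L$. Put $J_*=\log_2(10^8L^2)$ and $h_0=(L+1)/2$. Part (a) implies
$$5\cdot10^{-6}\le2\sum_{1\le J\le J_*}2^{-J}\big(\alpha_{2^J}(h_0)+\beta_{2^J}(h_0)\big)^2.\tag{6.2}$$

**Chaining.** Let
$$s_m(r)^2=\sup_h\mathbb E\|1_{>h+r}K^m1_{\le h}\|_2^2 .$$
Lemma 7, Markov's inequality and the finite speed of propagation give
$$s_m(r)^2\le16L^2r^{-p}M_p(m),\qquad s_m(r)=0\ \text{ if }m\le r.\tag{6.3}$$
In the terms of $\alpha_{2m}$ with exponent $k+m$, insert $1_{\le h+r}+1_{>h+r}$ between $K^k$ and $K^m$. By (6.1),
$$\alpha_{2m}(h)^2\le\alpha_m(h)^2+\big(\alpha_m(h+r)+s_m(r)\big)^2 .$$
Since $\alpha_m$ increases with $h$, this gives the first inequality below. The second is proved in the same way:
$$\alpha_{2m}(h)\le\sqrt2\,\alpha_m(h+r)+s_m(r),\qquad\beta_{2m}(h)\le\sqrt2\,\beta_m(h-r)+s_m(r).$$
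Also $\alpha_1(h)=\beta_1(h)=0$ for $\frac12<h<L+\frac12$. Thus, whenever $r_0+\dots+r_{J-1}<L/2$,
$$2^{-J/2}\big(\alpha_{2^J}(h_0)+\beta_{2^J}(h_0)\big)\le2\sum_{j<J}2^{-j/2}s_{2^j}(r_j).\tag{6.4}$$

**The case $p>2$.** Suppose $M_p(m)\le\varepsilon m^{p/2}$ for all $m\ge m_0$. Choose $r_j=L/(4(J-j)^2)$. For large $L$, all $r_j$ exceed $m_0$, so times below $m_0$ contribute nothing. With $\sigma=p/2-1>0$, (6.3) gives
$$2^{-j}s_{2^j}(r_j)^2\le C_p\,\varepsilon\,(J-j)^{2p}\,2^{-\sigma(J-j)}\,(2^J/L^2)^{\sigma}.$$
By (6.4), the $J$-th term of (6.2) is at most $C_p'\varepsilon(2^J/L^2)^\sigma$. Summing over $J\le J_*$ gives $5\cdot10^{-6}\le C_p''\varepsilon$. So $\varepsilon$ is bounded below by a positive constant depending only on $p$.

**The case $p=2$.** Suppose $M_2(m)\le\varepsilon m/(\log m)^5$ for all $m\ge m_0$. Choose $r_j=L/(4J_*)$. Only times $m>L/(4J_*)$ contribute, and for large $L$ they satisfy $m\geq m_0$ and $\log m\ge cJ_*$. So (6.3) gives
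$$2^{-j}s_{2^j}(r_j)^2\le C\varepsilon J_*^{-3}.$$
By (6.4), each term of (6.2) is at most $C\varepsilon/J_*$. There are at most $J_*$ terms, so $\varepsilon$ is again bounded below by a positive constant. ∎

## References

[A] M. Aizenman, Localization at weak disorder: some elementary bounds, *Rev. Math. Phys.* 6 (1994).

[ABJ1] J. Asch, O. Bourget, A. Joye, Localization properties of the Chalker–Coddington model, arXiv:1001.3625.

[ABJ2] J. Asch, O. Bourget, A. Joye, Dynamical localization of the Chalker–Coddington model far from transition, arXiv:1112.4093.

[AENSS] M. Aizenman, A. Elgart, S. Naboko, J. Schenker, G. Stolz, Moment analysis for localization in random Schrödinger operators, *Invent. Math.* 163 (2006).

[AG] M. Aizenman, G. M. Graf, Localization bounds for an electron gas, *J. Phys. A* 31 (1998).

[AM] M. Aizenman, S. Molchanov, Localization at large disorder and at extreme energies: an elementary derivation, *Commun. Math. Phys.* 157 (1993).

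[ASFH] M. Aizenman, J. Schenker, R. Friedrich, D. Hundertmark, Finite-volume fractional-moment criteria for Anderson localization, *Commun. Math. Phys.* 224 (2001).

[BES] J. Bellissard, A. van Elst, H. Schulz-Baldes, The noncommutative geometry of the quantum Hall effect, *J. Math. Phys.* 35 (1994).

[CC] J. T. Chalker, P. D. Coddington, Percolation, quantum tunnelling and the integer Hall effect, *J. Phys. C* 21 (1988).

[CCFS] J. T. Chayes, L. Chayes, D. S. Fisher, T. Spencer, Finite-size scaling and correlation lengths for disordered systems, *Phys. Rev. Lett.* 57 (1986).

[FHEA] I. C. Fulga, B. van Heck, J. M. Edge, A. R. Akhmerov, Statistical topological insulators, *Phys. Rev. B* 89 (2014).

[GKM] F. Germinet, A. Klein, B. Mandy, Delocalization for random Landau Hamiltonians with unbounded random variables, arXiv:0902.4300.

[GKS] F. Germinet, A. Klein, J. Schenker, Dynamical delocalization in random Landau Hamiltonians, *Ann. of Math.* 166 (2007).

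[K] A. Kitaev, Anyons in an exactly solved model and beyond, *Ann. Phys.* 321 (2006), Appendix C.

[MPP] G. Marcelli, L. Pigozzi, M. Porta, Longitudinal conductivity at integer quantum Hall transitions, arXiv:2503.01381.

[OAI] OpenAI, Pure-point spectrum for the two-dimensional Anderson model at every positive disorder, preprint (2026), github.com/openai/math.

[PRR] G. Panati, C. Rojas-Molina, V. Rossi, Dynamical delocalization in disordered 2D Chern insulators, arXiv:2604.27194.

[SM] L. Schweitzer, P. Markoš, Universal conductance and conductivity at critical points in integer quantum Hall systems, arXiv:cond-mat/0511010.

[SS] H. Schulz-Baldes, T. Stoiber, *Harmonic analysis in operator algebras and its applications to index theory and topological solid state systems*, Springer (2022).
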